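# Gaunt's 7/4 law for the planar monomer–dimer model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the singularity of the monomer–dimer model at close packing on the square and honeycomb lattices. As the monomer activity $z$ tends to $0$, the pressure satisfies $P(z)-P(0)\sim\mathcal A z^{8/7}$, where $\mathcal A$ is an explicit multiple of the pressure of a continuum Coulomb gas. This proves a 1969 prediction of Gaunt and disproves the planar case of a conjecture of Csikvári. We also show that the first-moment correlation length has order $z^{-4/7}$. The proof carries Ciucu's electrostatic description of holes in a dimer sea from finitely many holes to a positive density.

## 1. Introduction

Let $\mathcal L$ be the square or the honeycomb lattice. For a finite graph $G$ let $Z_G(z)=\sum z^{\#\text{monomers}}$, summed over all matchings; a monomer is an uncovered vertex. For $z>0$ the pressure and the monomer density are
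$$P(z)=\lim |G|^{-1}\log Z_G(z),\qquad \rho(z)=zP'(z),$$
with the limit taken along growing tori. Put $P(0)=P(0+)$. If $\mu_{\mathcal L}$ is the matching measure, that is, the limiting distribution of the roots of the matching polynomial [1], then
$$\rho(z)=\int\frac{z^2}{z^2+t^2}\,d\mu_{\mathcal L}(t).\tag{1.1}$$

### Previous results

Heilmann and Lieb [13] proved that $P$ is analytic for $z>0$, so $z=0$ is the only possible critical point. From series expansions, Gaunt [11] predicted that on these two lattices the dimer activity $z^{-2}$ diverges like a constant times $\rho^{-7/4}$. The best rigorous power bounds I know are
$$cz^2\le\rho(z)\le Cz\qquad(z\le1).$$
The lower bound follows from (1.1). The upper bound is due to Csikvári [6]. He conjectured there that, for every $d$, $\mu_{\mathbb Z^d}$ has a density bounded below near $0$, which would make his bound sharp.

Quitmann [21] proved that correlations on $\mathbb Z^d$ decay exponentially at rate at least $cz$, and posed the problem of improving this to $c\sqrt z$. Krauth and Moessner [16] proposed a screening length of order $\rho^{-1/2}$ from simulations and Debye theory.

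Much more is known about a *fixed number* of holes in a close-packed sea. The $r^{-1/2}$ law for two monomers on $\mathbb Z^2$ is due to Fisher and Stephenson, Hartwig, and Dubédat [9, 12, 8]. Ciucu [5] showed, for symmetric families of triangular holes, that holes interact like two-dimensional electric charges and obey a superposition principle.

### New results

Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^2$. Let $g$ be the function on $\mathbb T$ with $\Delta g=2\pi\delta_0-\frac1{2\pi}$ and $g(X)=\log|X|+o(1)$ at $0$. The Coulomb gas partition function is
$$\Xi(\zeta)=\sum_{r\ge0}\frac{\zeta^{2r}}{r!^2}\int_{\mathbb T^{2r}}\exp\Big(\frac12\sum_{i<j}\epsilon_i\epsilon_j\,g(X_i-X_j)\Big)dX,$$
where $r$ of the charges $\epsilon_i$ are $+1$ and $r$ are $-1$. Let $\mathsf G$ be the Barnes function.

**Theorem 1.** *The limit $\mathfrak p=\lim_{\zeta\to\infty}\log\Xi(\zeta)/(4\pi^2\zeta^{8/7})$ exists and lies in $(0,\infty)$. As $z\downarrow0$,*
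$$P(z)-P(0)\sim\mathcal A\,z^{8/7},\qquad \mathcal A_{\rm square}=\frac{\mathfrak p}{2}\Big(\frac{\mathsf G(3/2)^4}{2\pi}\Big)^{4/7},\qquad \mathcal A_{\rm honeycomb}=12^{1/14}\mathcal A_{\rm square}.$$

**Corollary 2.**

1. *Gaunt's law holds: $\rho\sim\frac87\mathcal Az^{8/7}$, or equivalently $z^{-2}\sim(8\mathcal A/7)^{7/4}\rho^{-7/4}$.*
2. *The entropy per site at monomer density $\rho$ is $P(0)+\frac78\rho\log\frac{8e\mathcal A}{7\rho}+o(\rho)$.*
3. *As $t\downarrow0$, $\mu_{\mathcal L}([-t,t])\sim\frac{2\mathcal A}{\pi}\sin(\frac{4\pi}7)\,t^{8/7}$. In particular Csikvári's conjecture fails for $d=2$.*

Let $n_x$ be the indicator of a monomer at $x$, and let $C(x,y)=\operatorname{Cov}(n_x,n_y)$ in infinite volume.

**Theorem 3.** *As $z\downarrow0$,*
$$\frac{\sum_y|y-x|\,|C(x,y)|}{\sum_y|C(x,y)|}\asymp z^{-4/7}.$$
*On $\mathbb Z^2$, any exponential decay rate of $C(x,y)$ is $O(z^{4/7}\log\frac1z)$. So the rate $c\sqrt z$ asked for in [21] fails for $d=2$.*

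We do not evaluate $\mathfrak p$. See [10] for the continuum gas and [22] for a non-rigorous closed form. We also do not prove exponential decay at rate $cz^{4/7}$.

### Method

Ciucu expands holes in the bulk as sums over defects on a line. Each term has a product formula, two Vandermonde products over a cross product [5, Prop. 4.1], and the sum produces Coulomb's law. We follow this scheme on a torus, with the defects in momentum space (§§3–6). A finite-size inequality (§2) then shows that tori carrying boundedly many monomers already determine the infinite-volume pressure to leading order. This is what lets us pass to a positive density.

Other borrowed ideas are the fermionic transfer matrix [18], Cauchy-determinant form factors [20] and their reading as vertex operators [15], the Lenard–Szegő bound [17], the Schur-function approach to Szegő's theorem [4], and 2-lifts [7].

Below, $c,C>0$ depend only on $\mathcal L$ and on any subscripts shown.

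## 2. Three inequalities

Draw $\mathcal L$ in horizontal layers that are alternately black and white, with unit spacing inside each layer. For the square lattice the layers are the diagonals. For the honeycomb lattice they are the lower and upper vertices of the horizontal zigzags. Put $\epsilon_x=1$ for black $x$ and $\epsilon_x=-1$ for white $x$.

A *step* is a black layer together with the next white layer. It has height $v=1$ (square) or $v=\sqrt3/2$ (honeycomb). For large $N\in12\mathbb N$ and even $M\ge N$, let $G_{N,M}$ be the quotient of $\mathcal L$ by $\langle(N,0),(0,vM)\rangle$. It has $2NM$ vertices, and we write $Z_{N,M}$ for its partition function. Let $\Gamma_N$ be this period lattice when $M$ is the even integer nearest $N/v$.

In a bipartite graph with a perfect matching, put $\mathcal C(B)=Z_{G-B}(0)/Z_G(0)$.

**Lemma 2.1.** *For distinct black $b_i$ and distinct white $w_j$, we have $\mathcal C(b_1,\dots,b_r,w_1,\dots,w_r)\le\operatorname{per}(\mathcal C(b_i,w_j))$. Hence, for vertex activities $z_x\ge0$,*
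$$Z_G((z_x))\le Z_G(0)\exp\sum_{b,w}z_bz_w\,\mathcal C(b,w).$$

*Proof.* Superimpose a perfect matching on a matching with the given monomers. The alternating path from $b_1$ has odd length and ends at some $w_j$. Exchanging the two matchings along this path is injective, and it moves the monomers $b_1,w_j$ to the other matching. Now use induction on $r$. ∎

**Lemma 2.2** (Csikvári [7]). *If $G'$ is a double cover of a bipartite graph $G$, with positive activities lifted from $G$, then $Z_{G'}\le Z_G^2$.*

*Proof.* A matching of $G'$ projects to a disjoint union of doubled edges, paths and even cycles, and this projection determines its weight. A doubled edge has one preimage. A path or cycle has at most two, and exactly two if the cover is trivial. ∎

For a lattice $\Gamma$ of colour-preserving translations, let $f(\Gamma)$ be the pressure of $\mathcal L/\Gamma$ minus $P(z)$. Deleting an edge changes $\log Z_G(z)$ by at most $\log(1+z^{-2})$. So $f(\langle u\rangle)$ is defined for cylinders, as the limit of $f(\langle u,u'\rangle)$ when the area diverges. For the same reason, $f(\Gamma)\to0$ when the shortest vector of $\Gamma$ diverges. Lemma 2.2 now gives
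$$0\le f(\Gamma')\le f(\Gamma)\quad\text{if $\Gamma'\subset\Gamma$ has index a power of }2.\tag{2.1}$$

**Lemma 2.3.** *If $L$ is a power of $2$, then $f(L\Gamma_N)\le\frac6Lf(\Gamma_N)$ for every $z>0$.*

*Proof.* Take $e=(1,0)$, $e'=(0,\sqrt3)$ for the honeycomb lattice, and $e=(1,1)$, $e'=(-1,1)$ for the square lattice. There are mirror lines parallel to $e$, spaced by $e'/2$, that bisect edges and contain no vertex.

On $\mathcal L/\langle re\rangle$, let $B$ be the transfer matrix from one such line to the next, indexed by the sets of crossing dimers. By mirror symmetry the transfer matrix over $e'$ is $T=B^*B\ge0$. It commutes with the unitary translation $\mathcal R$ by $e$. For $h'\ge h$ and any $j$,
$$\operatorname{Tr}(T^{h'}\mathcal R^j)\le\|T\|^{h'-h}\operatorname{Tr}T^h.$$
Taking logarithms,
$$f(\langle re,h'e'+je\rangle)\le\tfrac h{h'}f(\langle re,he'\rangle)+f(\langle re\rangle).\tag{2.2}$$

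Let $\Gamma^*=\langle re,he'\rangle$ with $h\le r$. Replace $r$ by $2^ir$ in (2.2), use (2.1), and let $i\to\infty$. This gives
$$f(\langle h'e'+je\rangle)\le\tfrac h{h'}f(\Gamma^*).$$
A rotation of $\mathcal L$ maps $e$ to $(e+e')/2$ (honeycomb) or to $e'$ (square). So $f(\langle Lre\rangle)\le\frac2Lf(\Gamma^*)$ for $L\ge2$. By (2.2) and (2.1) again,
$$f(L\Gamma^*)\le\tfrac1Lf(\Gamma^*)+f(\langle Lre\rangle)\le\tfrac3Lf(\Gamma^*).$$

For the honeycomb lattice, $\Gamma_N$ has the form $\Gamma^*$. For the square lattice take $\Gamma^*=\langle Ne,Ne'\rangle$ and apply (2.1) to $2\Gamma_N\subset\Gamma^*\subset\Gamma_N$. The cases $L\le2$ follow from (2.1) alone. ∎

## 3. Transfer operators

Write $\omega^u=e^{2\pi iu/N}$ and $[u]=2\sin(\pi u/N)$. Let $\mathbb U$ be the set of $N$th roots of unity. We work in the Hilbert space whose orthonormal basis is indexed by the subsets of $\mathbb U$.

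Let $\sigma_x^+$ add $x$ to a set, giving $0$ if $x$ is already present. Let $\sigma_x^-$ be its adjoint, $S^\pm=\sum_x\sigma^\pm_x$, and $\Pi$ complementation. Let $W(B,A)$ count the bijections $A\to B$ that send each $a$ to $a$ or $\omega a$. These are the matchings of a zigzag cycle that cover exactly $A$ below and $B$ above. Then
$$Z_{N,M}(z)=\operatorname{Tr}\prod_{t=1}^Me^{zS^-}Ue^{zS^+}W_t.\tag{3.1}$$
For the honeycomb lattice, $U=1$ and $W_t$ alternates between $W$ and $W^*$. For the square lattice, $U=\Pi W^*\Pi$ and $W_t=W$.

To see this, read one factor from the right. First $W_t$ produces the black vertices covered from below, and $e^{zS^+}$ adds the black monomers. The remaining black vertices are matched upwards, and $U$ produces the white vertices that are still free. Finally $e^{zS^-}$ removes the white monomers.

A *momentum set* is an $n$-element subset $K=\{k_1<\dots<k_n\}$ of $(\mathbb Z+\frac{n-1}2)\cap(-\frac N2,\frac N2]$. Let $K^c$ be its complement there and $\Sigma K$ its sum. For $0\le x_1<\dots<x_n<N$ put
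$$\Psi_K(\{\omega^{x_l}\})=i^{-\binom n2}N^{-n/2}\det(\omega^{k_jx_l}).$$
These vectors form an orthonormal basis. For $K_n=\{-\frac{n-1}2,\dots,\frac{n-1}2\}$, the vector $\Psi_n:=\Psi_{K_n}$ is
$$\Psi_n(A)=N^{-n/2}\prod_{\{a,b\}\subset A}|a-b|.$$

By multilinearity of the determinant, $W\Psi_K=\prod_{k\in K}(1+\omega^{-k})\Psi_K$. Here $\omega^{kN}=(-1)^{n-1}$ cancels the sign arising when a particle passes from $N-1$ to $0$. By Jacobi's complementary minor identity, $\Pi\Psi_K$ is a multiple of $\Psi_{N/2-K^c}$, with momenta read modulo $N$. Hence
$$\Pi W^*\Pi\,\Psi_K=\prod_{k\in K^c}(1-\omega^{-k})\Psi_K.$$

Put $\phi_1(u)=2|\cos\pi u|$, and use the following constants.

| | $\phi_0(u)$ | $\nu$ | $v$ | $\alpha=\phi_1(\nu/2)$ |
|---|---|---|---|---|
| square | $2\lvert\sin\pi u\rvert$ | $1/2$ | $1$ | $\sqrt2$ |
| honeycomb | $1$ | $2/3$ | $\sqrt3/2$ | $1$ |

The eigenvalue of $UW_t$ on $\Psi_K$ has modulus
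$$\Lambda(K)=\prod_{k\in K}\phi_1(k/N)\prod_{k\in K^c}\phi_0(k/N).$$
On the square lattice $UW$ is self-adjoint, since $W$ is $W^*$ times a rotation and $\Pi$ commutes with rotations. As $M$ is even, on both lattices $Z_{N,M}(0)=\sum_K\Lambda(K)^M$.

The function $\log(\phi_1/\phi_0)$ decreases in $|u|$ on $[-\frac12,\frac12]$. It vanishes at $u=\nu/2$ with slope $-2\pi v$. Put
$$\Lambda_0=\Lambda(K_{\nu N}),\qquad P_0=\tfrac12\int_{-1/2}^{1/2}\log\max(\phi_0,\phi_1)\,du.$$

Call $k$ *misplaced* if $k\in K$ and $|k|>\nu N/2$, or if $k\in K^c$ and $|k|<\nu N/2$. The *energy* $E(K)$ is the sum of $\big||k|-\nu N/2\big|$ over misplaced $k$, plus $\frac14$ if $|K|-\nu N$ is odd.

A set with $E(K)\le\sqrt N$ has a *label* $(m,\ell,\lambda,\mu)$, consisting of two integers and two partitions. To recover the set, take $K_{\nu N+m}+\ell$, add $\lambda_i$ to its $i$th largest element, and subtract $\mu_i$ from its $i$th smallest. Then
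$$E(K)=\tfrac14m^2+\ell^2+|\lambda|+|\mu|,\qquad\Sigma K=|K|\ell+|\lambda|-|\mu|.$$

**Lemma 3.1.**

(a) *We have $\log\Lambda_0=2NP_0+O(1/N)$ and $\Lambda(K)\le\Lambda_0e^{-cE(K)/N}$. Also $\sum_Ke^{-\tau E(K)}\le C_\tau$ for $\tau>0$.*

(b) *For a fixed label, $N\log(\Lambda(K)/\Lambda_0)\to-2\pi vE(K)$.*

(c) *Let $\|\cdot\|_n$ be the operator norm on the $n$-particle space, and $w_n=\|W\|_n$. Then $w_{n+1}/w_n=\phi_1(n/2N)(1+O(1/N))$ for $n\le3N/4$. For all $n$, $\|U\|_{n+1}w_n\le C\Lambda_0$.*

*Proof.* Write $\Lambda(K)$ as the product of $\max(\phi_0,\phi_1)(k/N)$ over $K\cup K^c$, times the product of $\min/\max$ over misplaced $k$. The function $\log\max(\phi_0,\phi_1)$ is smooth except for two jumps of size $2\pi v$ in its derivative.

If $|K|-\nu N$ is even, the kinks are midpoints of the grid, and Euler–Maclaurin gives $2NP_0+\frac{\pi v}{6N}+O(N^{-2})$ for the logarithm of the first product. If it is odd, the kinks are grid points and we get $2NP_0-\frac{\pi v}{3N}+O(N^{-2})$. The difference accounts for the $\frac14$ in $E$.

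The claims about $\Lambda$ now follow from the stated slope and the bound $|\log(\phi_1/\phi_0)|\ge c\big||u|-\nu/2\big|$. The sum in (a) is at most $C\prod_{j\ge1}(1+e^{-\tau j/2})^4$.

The norm $w_n$ is attained at $K_n$, and $K_{n+1}=(K_n-\frac12)\cup\{\frac n2\}$. Since $\phi_1$ is even, the shift by $\frac12$ changes $\sum_{K_n}\log\phi_1(k/N)$ by $O(1/N)$. This gives the ratio in (c).

The last bound is clear for the honeycomb lattice. For the square lattice put $j=\min(n,N-1-n)$. Then
$$\|U\|_{n+1}w_n=w_jw_{N-1-j}\le Cw_{j+1}w_{N-1-j}=C\Lambda(K_{j+1})\le C\Lambda_0.\qquad∎$$

## 4. A product formula for one monomer

### The limiting space

Let $\gamma$ be the law of independent standard complex Gaussians scaled so that $\mathbb E|p_k|^2=k$ for $k\ge1$. Put $p_{-k}=\bar p_k$. Regard symmetric functions as polynomials in the power sums $p_1,p_2,\dots$. The Hall inner product is then that of $L^2(\gamma)$. Define
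$$H_{\lambda\mu}=\sum_\beta(-1)^{|\beta|}s_{\lambda/\beta}(p)\,s_{\mu/\beta'}(\bar p)=\exp\Big(-\sum_{k\ge1}k\,\partial_{p_k}\partial_{\bar p_k}\Big)s_\lambda(p)s_\mu(\bar p).$$
The equality is the dual Cauchy identity [19].

Thus $H_{\lambda\mu}$ is the Wick product of $s_\lambda(p)$ and $s_\mu(\bar p)$. These functions form an orthonormal basis of $L^2(\gamma)$ and span the polynomials. Put $a_k=\sqrt{|k|}\,\partial_{p_k}$, so that $[a_k,a_l^*]=\delta_{kl}$. Then $H_{\lambda\mu}$ has eigenvalue $|\lambda|+|\mu|$ for
$$\mathcal N=\sum_{k\ne0}|k|a_k^*a_k.$$

Shifting every $p_k$ by a real number $t$ gives
$$\mathbb E_\gamma H_{\lambda\mu}(p+t)=s_\lambda[t]\,s_\mu[t],\qquad s_\lambda[t]:=s_\lambda|_{p_k=t}=\prod_{\square\in\lambda}\frac{t+c(\square)}{h(\square)},\tag{4.1}$$
where $c(\square)$ and $h(\square)$ are content and hook length.

Koike's formula [14] says that, if $\lambda$ and $\mu$ together have at most $n$ parts, the character of $U(n)$ with highest weight $(\lambda_1,\lambda_2,\dots,-\mu_2,-\mu_1)$ is $H_{\lambda\mu}$ evaluated at the power sums of the eigenvalues. With Weyl's character formula, this gives for a labelled $K$ of size $n$
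$$\Psi_K(A)=\Psi_n(A)\Big(\prod_{a\in A}a\Big)^\ell H_{\lambda\mu}(p(A)),\qquad p_k(A)=\sum_{a\in A}a^k.\tag{4.2}$$
We also have
$$\sigma_x^-\Psi_{n+1}(A)=N^{-1/2}\Psi_n(A)\prod_{a\in A}|x-a|.\tag{4.3}$$

### The product formula

For $|K|=n<N$ put
$$I(K)=\sum_A\Psi_n(A)\Psi_K(A)\prod_{a\in A}|1-a|,\qquad\Delta(K)=\prod_{i<j}[k_j-k_i].$$

**Lemma 4.1.** *With a sign depending only on $n$,*
$$I(K)=\pm\Big(\frac2N\Big)^n\frac{\Delta(K)\,\Delta(K_{n+1})}{\prod_{k\in K}\prod_{h\in K_{n+1}}[k-h]}.$$

*Proof.* Let $h_0<\dots<h_n$ be the elements of $K_{n+1}$. Use Cauchy–Binet and the identity $\sum_{x=0}^{N-1}\sin(\pi jx/N)=\cot(\pi j/2N)$ for odd $j$. They give
$$I(K)=N^{-n}\det\Big(\cot\tfrac{\pi(k_i-h_{j-1})}N-\cot\tfrac{\pi(k_i-h_j)}N\Big)_{i,j=1}^n.$$

Treat the $k_i$ as real variables and multiply row $i$ by $\prod_h[k_i-h]$. Each entry becomes a constant times a product of $n-1$ factors $[k_i-h]$, hence a linear combination of the $\omega^{jk_i}$ with $j\in K_n$. The determinant therefore becomes a constant times $\Delta(K)$.

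To find the constant, multiply row $i$ of the original matrix by $[k_i-h_i]$ and let $k_i\to h_i$. The limit is triangular with diagonal entries $-2$. This gives the stated formula. ∎

**Lemma 4.2.** *Let $K$ have a fixed label $(m,\ell,\lambda,\mu)$ and $n=|K|$. As $N\to\infty$,*
$$N^{-1/2}I(K_n)\sim F_N:=\mathsf G(\tfrac32)^2\Big(\frac{\sin\pi\nu}{\pi N}\Big)^{1/4},\qquad\frac{I(K)}{I(K_n)}\to\mathbf 1_{\ell=0}\,s_\lambda[-\tfrac12]\,s_\mu[-\tfrac12].$$

*Proof.* Put $D_n=I(K_n)$ for $0\le n<N$. By Lemma 4.1,
$$D_n=(2/N)^n\prod_{j=1}^{2n}[j/2]^{(-1)^j(2n+1-j)},\qquad\frac{D_{n+1}D_{n-1}}{D_n^2}=1-\frac{[1/2]^2}{[n+1/2]^2}.$$
Since $D_0=D_{N-1}=1$, it follows that $D_n=D_{N-1-n}$.

Let $R_n=\log D_n-\frac14\log\big(\frac N{2\pi}[n+\frac12]\big)$, which has the same symmetry. For $1\le n\le N/2$ its second difference is
$$\log\Big(1-\frac{[1/2]^2}{[n+1/2]^2}\Big)-\frac14\log\Big(1-\frac{[1]^2}{[n+1/2]^2}\Big)=O(n^{-4}).$$
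Its first difference vanishes at the centre. Therefore $|R_n-R_j|\le Cj^{-2}$ for $j\le n\le N-1-j$.

For fixed $j$, $D_j$ tends to $\prod_{i\le j}\Gamma(i)\Gamma(i+1)/\Gamma(i+\frac12)^2$. This product is asymptotic to $\mathsf G(\frac32)^2j^{1/4}$ as $j\to\infty$. The first claim follows.

For the second claim, moving an element from $k$ to $k+1$ multiplies $I/\Delta$ by $[k-n/2]/[k+1+n/2]$. Starting from $K_n+\ell$, a box of $\lambda$ with content $c$ thus contributes
$$[c+\ell-\tfrac12]\big/[n+c+\ell+\tfrac12].$$
A box of $\mu$ contributes the same with $-\ell$ in place of $\ell$.

By the $q$-hook-content formula [19, I.3], $\Delta(K)/\Delta(K_n)$ is asymptotic to the product of $[n+c(\square)]/[h(\square)]$ over the boxes of both partitions. The finitely many factors that couple the two ends tend to $1$. Hence
$$I(K)/I(K_n+\ell)\to s_\lambda[\ell-\tfrac12]\,s_\mu[-\ell-\tfrac12].$$
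Finally, for $\ell\ge0$,
$$\Big|\frac{I(K_n+\ell+1)}{I(K_n+\ell)}\Big|=\prod_{i=1}^n\frac{|[i-\ell-\frac12]|}{[i+\ell+\frac12]}=O(N^{-2\ell-1})$$
by telescoping. Negative $\ell$ is symmetric. ∎

For $|x|=1$ let $x^\bullet=(x^k)_{k\neq0}$ and $a(x)=\sum_{k\ne0}x^ka_k/\sqrt{|k|}$. Define the vertex operators
$$\mathcal V_\epsilon(x)=e^{\epsilon a(x)^*/2}e^{-\epsilon a(x)/2},\qquad\epsilon=\pm1,$$
as forms on polynomials. Thus $\mathcal V_+=\mathcal V_-^*$ and
$$\langle H,\mathcal V_-(x)H'\rangle=\mathbb E_\gamma\Big[\overline{H(p-\tfrac12x^\bullet)}\,H'(p+\tfrac12x^\bullet)\Big].$$

**Proposition 4.3.** *If $K$ and $K'$ have fixed labels $(m,\ell,\lambda,\mu)$ and $(m+1,\ell',\lambda',\mu')$, then*
$$\frac{\langle\Psi_K,S^-\Psi_{K'}\rangle}{NF_N}\to\mathbf 1_{\ell=\ell'}\int_0^{2\pi}e^{i\ell\theta}\langle H_{\lambda\mu},\mathcal V_-(e^{i\theta})H_{\lambda'\mu'}\rangle\frac{d\theta}{2\pi}.$$
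*The limit vanishes unless $\ell=\ell'$ and $\Sigma K=\Sigma K'$.*

*Proof.* Consider the probability measure on $n$-sets proportional to $\Psi_n(A)^2\prod_{a\in A}|1-a|$. By Lemma 4.2 and (4.1), the mean of $(\prod a)^jH(p(A))$ tends to $\mathbf 1_{j=0}\mathbb E_\gamma H(p-\frac12)$ when $H=H_{\lambda\mu}$. By linearity this holds for every polynomial $H$.

Equations (4.2) and (4.3) now give
$$F_N^{-1}\langle\Psi_K,\sigma_1^-\Psi_{K'}\rangle\to\mathbf 1_{\ell=\ell'}\langle H_{\lambda\mu},\mathcal V_-(1)H_{\lambda'\mu'}\rangle.$$
Replacing the site $1$ by $x$ multiplies the left side by $x^{\Sigma K'-\Sigma K}$. When $\ell=\ell'$ this exponent does not depend on $N$, and the right side is multiplied by $x^{\Sigma K'-\Sigma K-\ell}$. Average over $x$. ∎

## 5. A uniform bound

To sum these limits over all states we need the following estimate.

**Lemma 5.1.** *For every $\tau>0$ and every $K$, $\|S^\pm\Psi_K\|^2\le C_\tau N^{3/2}e^{\tau E(K)}$.*

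*Proof.* Since $\|[S^+,S^-]\|\le N$, it suffices to treat $S^-$. Since $\|S^-\|\le N$, we may assume that $N$ is large in terms of $\tau$ and that $E(K)\le\tau^{-1}\log N$. Write $|K|=n+1$, $H=H_{\lambda\mu}$ and $d=|\lambda|+|\mu|$.

*Step 1: a polynomial substitute for $|1-a|$.* Let $J=N/12$ and
$$q(t)=\sum_{j\le J}\binom{1/2}j(-t)^j=(1-t)^{1/2}(1+\delta(t)).$$
Differentiation gives
$$\delta'(t)=(J+1)\Big|\binom{1/2}{J+1}\Big|\,t^J(1-t)^{-3/2},$$
and the coefficient is $O(N^{-1/2})$. For $|t|\le1$ and $0\le s\le1$ we have $|1-st|\ge\frac12|1-t|$. Integrating along a radius therefore gives $|\delta(t)|\le C(N|1-t|)^{-3/2}$.

Take $r=1-C_1/N$, with $C_1$ so large that $|\delta|\le\frac12$ on $|t|\le r$. Write $\eta(t)=\log(1+\delta(rt))=\sum_{k\ge1}\eta_kt^k$. Then $|\eta|\le C$ on the unit disc, and
$$\sum_{a\in\mathbb U}|\eta(a)|\le C,\qquad\sum_kk\eta_k^2\le C\int_{|t|<r}|\delta'|^2\le C.$$

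For $x,y\in\mathbb U$ define
$$Q=\prod_{a\in A}q(ra\bar x)q(ra\bar y)=\exp\sum_{k\ge1}c_kp_k(A),\qquad c_k=(\bar x^k+\bar y^k)\Big(\eta_k-\frac{r^k}{2k}\Big).$$
Since $|1-a|\le r^{-1/2}|1-ra|$, every $A\subset\mathbb U$ satisfies
$$\prod_{a\in A}|x-a||y-a|\le C|Q|^2.$$
In $\sum k|c_k|^2$ the cross terms add up to $-2\eta(r)-2\operatorname{Re}\eta(rx\bar y)=O(1)$. Hence
$$\mathbb E_\gamma|Q|^2=\exp\sum_kk|c_k|^2\le CN^{1/2}|1-r^2x\bar y|^{-1/2}.\tag{5.1}$$

*Step 2: passage to the unitary group.* By (4.2), (4.3) and the inequality $2|uu'|\le|u|^2+|u'|^2$,
$$\|S^-\Psi_K\|^2\le\frac CN\sum_{x,y}\ \sum_{|A|=n}\Psi_n(A)^2\,|Q|^2\,|H(p(A)+x^\bullet)|^2.\tag{5.2}$$
In each point of $A$ the summand is a trigonometric polynomial of degree at most $n-1+2J+d<N$. So the sum over $A$ equals the corresponding integral. That integral is the mean of $|Q|^2|H(p+x^\bullet)|^2$ over the eigenvalues of a Haar matrix in $U(n)$.

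*Step 3: passage to $\gamma$.* Let $F$ be $Q$ times a polynomial in $p_1,p_2,\dots$, and expand $F=\sum F_\beta s_\beta$. The series converges in both $L^2$ spaces, because $q(rt)$ has no zero in the closed unit disc. By Schur orthogonality,
$$\mathbb E_{U(n)}|F|^2=\sum_{\beta\text{ with at most }n\text{ parts}}|F_\beta|^2\le\mathbb E_\gamma|F|^2.\tag{5.3}$$

The quantity $e^{-\tau d}|H(p)|^2$ is one term in the diagonal of the kernel of $e^{-\tau\mathcal N}$ in the variables $p_1,\dots,p_d$. So Mehler's formula gives
$$|H(p)|^2\le C_\tau e^{\tau d}\exp\sum_{k\le d}\vartheta_k\frac{|p_k|^2}k,\qquad\vartheta_k=\frac2{e^{\tau k}+1}<1.$$
Insert this bound at $p+x^\bullet$, expand the exponential, and apply (5.3) term by term.

Weighting $\gamma$ by $|Q|^2$ shifts $p_k$ by $k\bar c_k=O(k)$. The sum over $A$ in (5.2) is therefore at most
$$C_\tau e^{\tau d}\,\mathbb E_\gamma|Q|^2\prod_{k\ge1}\frac1{1-\vartheta_k}\exp\frac{\vartheta_k|x^k+k\bar c_k|^2}{k(1-\vartheta_k)}\le C_\tau'e^{\tau d}\,\mathbb E_\gamma|Q|^2.$$
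Now use (5.1) and $\sum_{x,y}|1-r^2x\bar y|^{-1/2}\le CN^2$. ∎

## 6. The superposition principle on the torus

Fix charges $\epsilon_1,\dots,\epsilon_{2r}$ with sum $0$. Let $Y(t_1,\dots,t_{2r})$ count the matchings of $G_{N,M}$ with exactly $2r$ labelled monomers, the $j$th having charge $\epsilon_j$ and lying in step $t_j$. Then
$$Z_{N,M}(z)=\sum_r\frac{z^{2r}}{r!^2}\sum_{t_1,\dots,t_{2r}}Y(t_1,\dots,t_{2r}).\tag{6.1}$$

**Lemma 6.1.** *For all even $M\ge N$ we have $\Lambda_0^M\le Z_{N,M}(0)\le C\Lambda_0^M$, and*
$$Y(t,t')\le C\Lambda_0^MN^{3/2}e^{-c\operatorname{dist}(t,t')/N},\qquad Y(t_1,\dots,t_{2r})\le C\Lambda_0^M\,r!\,(CN^{3/2})^r.$$
*Here $\operatorname{dist}$ is the distance in $\mathbb Z/M\mathbb Z$.*

*Proof.* The first claim follows from Lemma 3.1(a).

By (3.1), $Y(t,t')$ is a trace containing one $S^+$ and one $S^-$. The operator $S^+$ splits one factor $UW_t$, and the two parts contribute at most $C\Lambda_0$ by Lemma 3.1(c). The other $M-1$ factors form two stretches, of lengths $j\le j'$.

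Let $K$ be the state on the longer stretch and $K'$ the state on the shorter one. Their sizes differ by one, so $E(K)+E(K')\ge\frac14$. Hence
$$\Lambda(K)^{j'}\Lambda(K')^j\le\Lambda_0^{M-1}e^{-cj'E(K)/2N}e^{-cj/8N}.$$
Summing the squared matrix elements over $K'$ gives $\|S^\pm\Psi_K\|^2$. Since $j'\ge N/4$, the sum over $K$ is $O(N^{3/2})$, by Lemma 5.1 with small $\tau$ and Lemma 3.1(a). This proves the two-point bound. The last bound follows from it and Lemma 2.1. ∎

**Proposition 6.2.** *Let $N\to\infty$ and $vM/N\to1$. Let $2\pi t_j/M\to s_j$, where the $s_j\in(0,2\pi)$ are distinct. With $X_j=(\theta_j,s_j)$,*
$$\frac{\alpha^r\,Y(t_1,\dots,t_{2r})}{\Lambda_0^M(NF_N)^{2r}}\to\int\Theta(X)\exp\Big(\frac12\sum_{i<j}\epsilon_i\epsilon_jg(X_i-X_j)\Big)\prod_j\frac{d\theta_j}{2\pi},$$
*where $c\le\Theta\le C$ uniformly in $r$ and $X$.*

*Proof.* Relabel so that $s_1<\dots<s_{2r}$. Expand the trace for $Y$ over the states between consecutive insertions. Each stretch has length of order $N$. By Lemmas 3.1 and 5.1, the normalized terms are bounded by $C'\exp(-c'\sum E)$, with constants depending on the $s_j$. So we may pass to the limit label by label.

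By Proposition 4.3, a term survives only if all its states have the same $\ell$ and the same $\Sigma K$. The eigenvalue of $W$ has phase $\omega^{-\Sigma K/2}$. On the square lattice, taking momenta in $(0,N)$, the eigenvalue of $U$ has phase
$$\prod_{k\in K^c}\omega^{(N/2-k)/2}=(-1)^\ell\omega^{\Sigma K/2}.$$
Since $M$ is even, the phases cancel on both lattices.

By Lemma 3.1(b), a stretch of scaled length $s$ contributes $e^{-sE}$. By Lemma 3.1(c), each of the $r$ factors split by an $S^+$ has modulus asymptotic to $\Lambda_0/\alpha$.

Put $u(s)=\sum_{s_j<s}\epsilon_j$. The limit is the average over $\theta$ of
$$\sum_me^{-\frac14\int_0^{2\pi}(m+u)^2}\cdot\sum_\ell e^{-2\pi\ell^2-i\ell\sum\epsilon_j\theta_j}\cdot\operatorname{Tr}\Big[e^{-(2\pi-s_{2r})\mathcal N}\mathcal V_{\epsilon_{2r}}(e^{i\theta_{2r}})\cdots\mathcal V_{\epsilon_1}(e^{i\theta_1})e^{-s_1\mathcal N}\Big],$$
where $e^{-(s_{j+1}-s_j)\mathcal N}$ stands between consecutive vertex operators.

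For a single oscillator, with factors ordered by decreasing $j$,
$$\operatorname{Tr}\Big[q^{a^*a}\prod_je^{b_ja^*}e^{b_j'a}\Big]=\frac1{1-q}\exp\Big(\sum_{i>j}b_i'b_j+\frac q{1-q}\sum_{i,j}b_i'b_j\Big).$$
This identity also shows that $e^{-\tau\mathcal N}e^{\pm a(x)^*/2}$ is Hilbert–Schmidt, uniformly in $x$. That justifies the exchange of sums and integrals above.

For mode $k\ne0$ take $q=e^{-2\pi|k|}$ and
$$b_j=\frac{\epsilon_je^{-ik\theta_j+|k|s_j}}{2\sqrt{|k|}},\qquad b_j'=-\frac{\epsilon_je^{ik\theta_j-|k|s_j}}{2\sqrt{|k|}}.$$
We have $\sum_{i<j}\epsilon_i\epsilon_j=-r$. If $\bar u$ is the mean of $u$, then
$$\int_0^{2\pi}(u-\bar u)^2=-\sum_{i<j}\epsilon_i\epsilon_j\frac{(s_j-s_i)(2\pi-s_j+s_i)}{2\pi}.$$
For $0<s<2\pi$ the Fourier expansion of $g$ in $\theta$ is
$$g(\theta,s)=\frac{s(2\pi-s)}{4\pi}-\sum_{k\ge1}\frac{(e^{-ks}+e^{-k(2\pi-s)})\cos k\theta-2e^{-2\pi k}}{k(1-e^{-2\pi k})}.$$
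Multiplying over all modes therefore gives the stated formula, with
$$\Theta=\prod_{k\ge1}(1-e^{-2\pi k})^{-2}\sum_me^{-\pi(m+\bar u)^2/2}\sum_\ell e^{-2\pi\ell^2}\cos\Big(\ell\sum_j\epsilon_j\theta_j\Big).$$
This lies between two positive absolute constants. ∎

Put
$$\kappa=\frac{\mathsf G(3/2)^2}{v\sqrt\alpha}\Big(\frac{\sin\pi\nu}{2\pi^2}\Big)^{1/4},\qquad\text{so that}\qquad\frac{NMF_N}{4\pi^2\sqrt\alpha}\sim\kappa\Big(\frac N{2\pi}\Big)^{7/4}.$$

**Corollary 6.3.** *$\Xi(\zeta)$ is finite for every $\zeta>0$. If $vM/N\to1$ and $\kappa z(N/2\pi)^{7/4}\to\zeta$, then*
$$\limsup\big|\log Z_{N,M}(z)-2NMP_0-\log\Xi(\zeta)\big|\le C,$$
*with $C$ independent of $\zeta$.*

*Proof.* View (6.1) as a series of Riemann sums in the $t_j$. Proposition 6.2 gives convergence of the integrands almost everywhere. Lemma 6.1 bounds them uniformly, and it bounds the $r$th term of $Z_{N,M}(z)/\Lambda_0^M$ by $C(C\zeta^2)^r/r!$.

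By dominated convergence, $Z_{N,M}(z)/\Lambda_0^M$ has a finite limit between $c\,\Xi(\zeta)$ and $C\,\Xi(\zeta)$. Finally, $M\log\Lambda_0=2NMP_0+O(1)$. ∎

## 7. Proof of Theorem 1 and Corollary 2

Since $Z_{N,M}(z)\ge\Lambda_0^M$, we have $P(z)\ge P_0$.

Fix $\zeta\ge1$. Write $\zeta=L^{7/4}s$, where $L$ is a power of $2$ and $1\le s<2^{7/4}$. As $z\to0$, choose $N\in12\mathbb N$ with $\kappa z(N/2\pi)^{7/4}\to s$.

Corollary 6.3 for $\Gamma_N$, together with $P(z)\ge P_0$, gives $f(\Gamma_N)\le CN^{-2}$ for small $z$. By Lemma 2.3,
$$0\le f(L\Gamma_N)\le CL^{-1}z^{8/7}.$$

The number of vertices of $\mathcal L/L\Gamma_N$ is asymptotic to $\frac{8\pi^2}v(\zeta/\kappa z)^{8/7}$. Corollary 6.3 applies to this torus with parameter $\zeta$. Therefore
$$\limsup_{z\to0}\left|\frac{2(P(z)-P_0)}{v(\kappa z)^{8/7}}-\frac{\log\Xi(\zeta)}{4\pi^2\zeta^{8/7}}\right|\le C\zeta^{-4/7}.$$
The first quotient does not depend on $\zeta$, and the second does not depend on $z$. So they converge to a common finite limit $\mathfrak p$. Thus $P(0)=P_0$ and $\mathcal A=\frac v2\mathfrak p\kappa^{8/7}$.

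For the square lattice $\kappa=\mathsf G(3/2)^2/\sqrt{2\pi}$. For the honeycomb lattice $\kappa$ is $2\cdot3^{-3/8}$ times this. The stated amplitudes follow.

It remains to show that $\mathfrak p>0$. Let $r$ be a perfect square, and cut $\mathbb T$ into $r$ equal square cells. Restrict the $r$th term of $\Xi$ to configurations with one charge of each sign in each cell. There are $r!^2$ assignments of labels, each of volume $(4\pi^2/r)^{2r}$.

Apply Jensen's inequality. The mean interaction between two different cells is zero, since both are neutral. Within a cell, the mean of $-g/2$ is at least $\frac14\log r-C$. Hence
$$\Xi(\zeta)\ge(c\,\zeta^2r^{-7/4})^r.$$
Choosing $r\asymp\zeta^{8/7}$ with $c\,\zeta^2r^{-7/4}\ge e$ gives $\mathfrak p>0$. This proves Theorem 1. ∎

For Corollary 2, note that by (1.1) $\rho$ is increasing and is concave in $z^2$. So the asymptotics of $P$ may be differentiated twice, by the monotone density theorem [3, §1.7]:
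$$\rho\sim\tfrac87\mathcal Az^{8/7},\qquad z\rho'\sim\tfrac87\rho.\tag{7.1}$$
This gives part 1. The entropy is $P(z)-\rho\log z$, which gives part 2. Part 3 follows from (1.1), the Tauberian theorem for Stieltjes transforms [3, §1.7], and
$$\int_0^\infty\frac{z^2}{z^2+t^2}\,d(t^{8/7})=\frac{4\pi/7}{\sin(4\pi/7)}\,z^{8/7}.\qquad∎$$

## 8. Proof of Theorem 3

We use two known facts.

* $Z_G\neq0$ whenever all vertex activities have positive real part [13].
* For fixed $z>0$ and bounded degree, the probability of a monomer at $x$ is determined by the ball of radius $R$ about $x$, up to an error exponentially small in $R$ [2].

Conditioning on a monomer amounts to deleting a vertex. So the second fact shows that covariances on tori converge, and that they decay exponentially, uniformly in the torus.

### A nonlinear response inequality

On a bipartite torus with positive activities let $q_x=\epsilon_xn_x$. Then $\sum_xq_x=0$. In this subsection $C(x,y)$ is the covariance on the torus.

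**Lemma 8.1.** *Let $S$ be a set of vertices, $x\notin S$, and $q(S)=\sum_{y\in S}q_y$. Then*
$$\psi(s):=\frac{\mathbb E[q_xs^{q(S)}]}{\mathbb E[s^{q(S)}]}=\beta_0+\sum_{i\ge1}\frac{\beta_i}{s+s_i},\qquad\beta_i,s_i\ge0\quad(i\ge1).$$
*In particular $\operatorname{Cov}(q_x,q_y)\le0$ for $y\ne x$, and $\psi(1)-\psi(e)\ge\frac12\sum_{y\in S}|C(x,y)|$.*

*Proof.* The Laurent polynomial $\mathbb E\prod_yu_y^{q_y}$ is homogeneous of degree $0$. By [13] it is therefore nonzero whenever all $u_y$ lie in one open half-plane bounded by a line through $0$.

Set $u=s$ on $S$, $u_x=w$, and $u=1$ elsewhere. Up to a power of $w$, the result has the form $A(s)+wB(s)$, and $\psi$ equals $B/(A+B)$ up to an additive constant. For $\operatorname{Im}s>0$ there is no zero with $\operatorname{Im}w>0$ or with $w=1$. So either $B=0$ or $\operatorname{Im}(A/B)\ge0$, and in both cases $\operatorname{Im}\psi\le0$.

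A real rational function with this property that is bounded on $(0,\infty)$ has the stated form. Termwise, $\psi'(1)\le0$ and $\psi(1)-\psi(e)\ge(1-e^{-1})|\psi'(1)|$. Since $\psi'(1)=\sum_{y\in S}\operatorname{Cov}(q_x,q_y)$, both conclusions follow. ∎

**Lemma 8.2.** *Let $\Phi(\varphi)=\log\mathbb E\exp\sum_x\varphi_x(q_x-\mathbb Eq_x)$. For $\varphi\ge0$,*
$$\Phi(\varphi)\ge\frac14\sum_{x,y}|C(x,y)|\,(|\varphi_x-\varphi_y|-3)_+.$$

*Proof.* The function $\Phi$ is convex and $\sum_x\partial_x\Phi=0$. Lemma 8.1, applied with tilted activities, gives $\partial_x\partial_y\Phi\le0$ for $x\ne y$.

For integers $j\ge0$ put $\varphi^j=(\varphi-j)_+$ and $u=\varphi^j-\varphi^{j+1}\in[0,1]$. By convexity,
$$\Phi(\varphi^j)-\Phi(\varphi^{j+1})\ge\sum_x(1-u_x)\big(-\partial_x\Phi(\varphi^{j+1})\big).$$
Let $S=\{\varphi\ge j+2\}$, so that $\varphi^{j+1}\ge\mathbf 1_S$. If $u_x<1$, both of these functions vanish at $x$. Hence
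$$-\partial_x\Phi(\varphi^{j+1})\ge-\partial_x\Phi(\mathbf 1_S)\ge\tfrac12\sum_{y\in S}|C(x,y)|.$$

Keep only the $x$ with $\varphi_x\le j$, for which $u_x=0$, and sum over $j$. The ordered pair $(x,y)$ is counted at least $(\varphi_y-\varphi_x-3)_+$ times. Symmetrizing in $x$ and $y$ gives the claim. ∎

### The lower bound

Let $\Sigma_+$ be the sum of $|C(x,y)|$ over $y\ne x$ of the same colour as $x$. Let $\Sigma_-$ be the sum over $y$ of the opposite colour. By Lemma 8.1 the first covariances are nonpositive and the second are nonnegative.

Neutrality and differentiation in $z$ give the following identities on tori, and hence in infinite volume:
$$\Sigma_++\Sigma_-=\rho(1-\rho),\qquad z\rho'=\rho(1-\rho)-\Sigma_++\Sigma_-.$$
So $\sum_y|C(x,y)|=2\rho(1-\rho)$, and (7.1) gives $\Sigma_+\sim\frac37\rho$.

Each term of $\Sigma_+$ is at most $\rho^2$. So at least half of $\Sigma_+$ comes from $|y-x|\ge c\rho^{-1/2}$. Since $\rho^{-1/2}\asymp z^{-4/7}$, the lower bound follows.

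### The upper bound

Choose $N\asymp z^{-4/7}$, $M=2^iN$ and $G=G_{M,M}$. Let $t(x)$ be the step containing $x$, and put $\varphi_x=c_1\operatorname{dist}(t(x),0)/N$. Here $c_1$ is half the decay constant in Lemma 6.1.

Lemma 2.2 compares $G$ with $G_{N,M}$. Lemmas 2.1 and 6.1 then give
$$\frac1{|G|}\log Z_G((ze^{\epsilon_x\varphi_x}))\le\frac{\log Z_{N,M}(0)+Cz^2N^{3/2}\cdot NM}{2NM}\le P_0+CN^{-2}.$$
Also $|G|^{-1}\log Z_G(z)\ge P(z)\ge P_0$ by (2.1), and each step has mean charge zero. Thus $\Phi(\varphi)\le C|G|N^{-2}$.

Apply Lemma 8.2 and let $i\to\infty$. We obtain
$$\sum_y|C(x,y)|\,\big(c_1|t(y)-t(x)|/N-3\big)_+\le CN^{-2}.$$
Since $\sum_y|C(x,y)|\asymp N^{-2}$, the first moment in the vertical direction is $O(1/N)$. Rotating about $x$ by $90^\circ$ (square) or $120^\circ$ (honeycomb) gives the same bound in an independent direction. Dividing by $\sum_y|C(x,y)|$ proves the upper bound.

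### Exponential rates on $\mathbb Z^2$

Use the usual coordinates, and suppose that $|C(x,y)|\le C_ze^{-\mathfrak m|x-y|_\infty}$. We may assume $0<\mathfrak m\le1$. Let $C_j$ be the covariance at distance $j$ along an axis.

On an even torus, condition on the dimers crossing a pair of opposite mirror lines that bisect edges. The two halves are then independent and have mirror-image laws. Cauchy–Schwarz, with a mirror adjacent to $x$, gives in the limit
$$|C(x,y)|^2\le C_1C_{2r-1}\le C_{2r-1},\qquad r=|x-y|_\infty\ge1.$$
Iterating, $|C(x,y)|^{2^i}\le C_{2^i(r-1)+1}$ for all $i\ge1$. Letting $i\to\infty$ gives $|C(x,y)|\le e^{-\mathfrak m(r-1)}$. Therefore
$$c\rho\le\Sigma_+\le\sum_{r\ge1}8r\min\big(\rho^2,e^{-\mathfrak m(r-1)}\big)\le C\rho^2\mathfrak m^{-2}\log^2(1/\rho).$$
So $\mathfrak m\le Cz^{4/7}\log(1/z)$. This completes the proof of Theorem 3. ∎
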